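\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\mfk}{\mathfrak{m}}
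\newcommand{\nfk}{\mathfrak{n}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Weil}{Weil}
\DeclareMathOperator{\cl}{cl}
\numberwithin{equation}{section}

\begin{document}

\title[Higher derivatives of triple product $L$-functions]{On higher derivatives of triple product $L$-functions over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

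\begin{abstract}
We prove a Gross-Kudla formula for derivatives of every order over function fields of odd characteristic. Take three everywhere unramified cuspidal representations of $\PGL_2$ with no common self-twist. For each even $r$, we express the $r$-th central derivative of their triple product $L$-function as the self-intersection number of an isotypic component of the diagonal cycle, in the triple product of the moduli stack of shtukas with $r$ legs. In particular, these cycles determine the central vanishing order. The proof compares triple intersections of Hecke correspondences with derivatives of the Siegel-Eisenstein series of degree $3$.
\end{abstract}

\maketitle

\section*{Introduction}

Kudla's program \cite{Kud} interprets derivatives of Siegel-Eisenstein series as intersection numbers. One of its sources is the triple product $L$-function, which is an integral of the Siegel-Eisenstein series of degree $3$ (cf.\ \cite{Gar} and \cite{PSR}). Gross and Kudla \cite{GKu} conjectured that its central derivative is the height of a modified diagonal cycle on the triple product of a Shimura curve. Gross and Keating \cite{GKe} computed the relevant triple intersections of modular correspondences, and Yuan, Zhang and Zhang \cite{YZZ} treated the conjecture under restrictions on the ramification. Over function fields, Wei studied the central value in \cite{Wei1}. In \cite{Wei2}, with the triple product as one motivation, he studied the first derivative of Siegel-Eisenstein series and gave it a geometric meaning in degree $1$. In this article we prove the triple product formula over function fields in the unramified case, for derivatives of arbitrary order.

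Let $k$ be the function field of a smooth projective geometrically connected curve $X$ of genus $g_k$ over $\FF_q$, with $q$ odd, and let $G=\PGL_2$. Let $\pi_1,\pi_2,\pi_3$ be everywhere unramified cuspidal automorphic representations of $G(\AA_k)$, and put $\Pi=\pi_1\otimes\pi_2\otimes\pi_3$. We normalize the triple product $L$-function, of degree $8$, by
$$\widetilde L(s,\Pi):=q^{8(g_k-1)(s-1/2)}L(s,\pi_1\times\pi_2\times\pi_3).$$
It is invariant under $s\mapsto 1-s$, so its odd central derivatives vanish.

For even $r\ge 0$, let $S\to X^r$ be the moduli stack of $G$-shtukas with $r$ legs, and let $S^n$ be its $n$-th fiber power over $X^r$. Then $S^3$ is smooth of dimension $4r$, and the diagonal $\Delta^r\colon S\to S^3$ is a cycle of the middle dimension. It is not proper. However, the $\Pi$-eigenspace $H_\Pi$ of the Hecke algebra in $H^{4r}_c(S^3_{\overline\FF_q},\overline{\mathbb Q}_\ell(2r))$ is finite dimensional, and the cup product $(\cdot,\cdot)$ is perfect on it (cf.\ Section~\ref{sec:cusp}). Hence there is a unique $\Delta^r_\Pi\in H_\Pi$ such that $(\Delta^r_\Pi,w)=\int_{\Delta^r}w$ for all $w\in H_\Pi$. Our main result is the following.

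\begin{thm}\label{thm:A}
\text{\rm (cf.\ Theorem~\ref{thm:main})}
Suppose that no non-trivial quadratic character $\chi$ satisfies $\pi_i\otimes\chi\cong\pi_i$ for all three $i$. Then for every even $r\geq 0$,
$$(\Delta^r_\Pi,\Delta^r_\Pi)=\frac{q^{6-6g_k}}{8\prod_{i=1}^3L(1,\pi_i,\Ad)}\cdot\frac{\widetilde L^{(r)}(1/2,\Pi)}{(\ln q)^r}.$$
\end{thm}

The hypothesis holds as soon as one $\pi_i$ is not dihedral. When it fails, the $L$-function is a product of abelian $L$-functions. We do not treat that case, nor ramified representations. For $r=0$ the theorem is the analogue of Ichino's formula \cite{Ich}, with the same constant. Combining the theorem with the Riemann hypothesis gives:

\begin{cor}\label{cor:B}
Under the same hypothesis, let $r_0=\ord_{s=1/2}\widetilde L(s,\Pi)$. Then $(\Delta^r_\Pi,\Delta^r_\Pi)$ is zero for even $r<r_0$ and is positive for even $r\ge r_0$. In particular $\Delta_\Pi^r\neq0$ for all even $r\ge r_0$.
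\end{cor}

The first formula for derivatives of all orders is the Gross-Zagier formula of Yun and Zhang \cite{YZ1}, which was extended to ramified cases in \cite{YZ2} and \cite{Bie}. Feng, Yun and Zhang \cite{FYZ1} proved a higher Siegel-Weil formula for unitary groups (see also \cite{FHM}), and Chen and Howard \cite{CH} derived a formula for base change $L$-functions from a low-dimensional extension of it. Liu and Wang (cf.\ \cite{LW} and \cite{Wa1}) proposed a general framework for strongly tempered spherical varieties, a class containing $G^3/G$, and carried it out for $\GL_n\times\GL_{n-1}$. Wang \cite{Wa2} also treated the twofold diagonal and the adjoint $L$-function. We are not aware of an earlier formula for a derivative of order at least $2$ of the triple product $L$-function.

Theorem~\ref{thm:A} rests on an identity for individual Fourier coefficients. A ternary quadratic form $T$ on $X$ gives a normalized Fourier coefficient $J_T(s)$ of the Siegel-Eisenstein series, and a special $0$-cycle $[Z_T]$ over $S^2$. The following is a Gross-Keating formula with $r$ legs.

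\begin{thm}\label{thm:C}
\text{\rm (cf.\ Theorem~\ref{thm:GK})}
If $T$ is non-singular and primitive, then $\deg [Z_T]=(\ln q)^{-r}J_T^{(r)}(0)$.
\end{thm}

As in \cite{YZ1} and \cite{FYZ1}, the degree is the trace of Frobenius composed with the $r$-th power of one operator on the cohomology of a projective variety. We compute that operator directly, with Chern classes and the Bruhat-Tits tree.

Two difficulties separate Theorem~\ref{thm:C} from Theorem~\ref{thm:A}: the singular Fourier coefficients, and the non-properness of the diagonal. We remove both by choosing the Hecke operators which project onto the $\pi_i$. One place of very large degree makes the intersection of the first two correspondences proper, and finitely many inert places then exclude all singular $T$. The idea of choosing Hecke operators to avoid degenerate terms goes back to \cite{GZ} and \cite{GKe}.

We fix notation in Section~\ref{sec:pre}. In Section~\ref{sec:eis} we express $\widetilde L(s,\Pi)$ through the $J_T(s)$. The special cycles are introduced in Section~\ref{sec:geo}, and Theorem~\ref{thm:C} is proved in Section~\ref{sec:der}. Section~\ref{sec:cusp} constructs the Hecke projectors and the class $\Delta^r_\Pi$. Theorem~\ref{thm:A} and Corollary~\ref{cor:B} are proved in Section~\ref{sec:main}.

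\section{Preliminary}\label{sec:pre}

\subsection{Basic setting}
For a place $v$ of $k$, let $k_v$, $O_v$, $\varpi_v$ and $q_v$ be the completion, its valuation ring, a uniformizer and the order of the residue field. Put $\AA=\AA_k$ and $\OO=\prod_vO_v$, and let $\zeta$ be the zeta function of $X$. For a quadratic extension $K/k$, let $\chi_K$ be its character. Fix a non-trivial character $\psi$ of $k\backslash\AA$, and an idele $\delta$ such that $\psi_0(x):=\psi(\delta^{-1}x)$ has conductor $O_v$ at every $v$. Then $|\delta|=q^{2-2g_k}$.

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\CC$. Cohomology is taken over $\overline\FF_q$ with these coefficients, and Tate twists are omitted.

For a groupoid $\mathcal G$ we write $\int_{\mathcal G}f=\sum_xf(x)/\#\Aut(x)$. For a split connected reductive group $H$, integration over $\Bun_H(\FF_q)=H(k)\backslash H(\AA)/H(\OO)$ corresponds to the Haar measure for which $H(\OO)$ has volume $1$. The resulting bilinear pairing of functions is denoted by $\langle\cdot,\cdot\rangle$.

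\subsection{Unramified cusp forms}
The spherical Hecke algebra $\Hcal$ of $G$ has a basis $h_D$ indexed by the effective divisors. The operator $h_D$ sums over the subsheaves of a rank $2$ bundle whose inclusion has determinant with divisor $D$. If $D$ and $D'$ are disjoint, then $h_{D+D'}=h_Dh_{D'}$. We say that $D$ \emph{occurs} in $f\in\Hcal$ if the coefficient of $h_D$ is non-zero. We say that $f$ is \emph{prime to} a set of places if every divisor occurring in $f$ is.

Let $t_D$ be an idele with divisor $D$. For a function $\phi$ on $\Bun_G(\FF_q)$ put
$$W_D(\phi):=\int_{k\backslash\AA}\phi\left(\begin{pmatrix}\delta^{-1}t_D&x\\0&1\end{pmatrix}\right)\psi(-x)\,dx,$$
where $dx$ has total mass $1$. The usual coset representatives give
\begin{equation}\label{eq:whit}
W_0(h_D\phi)=q^{\deg D}W_D(\phi).
\end{equation}

Let $\pi$ be an everywhere unramified cuspidal representation of $G(\AA)$. Denote by $\lambda_\pi\colon\Hcal\to\CC$ its character, and by $\phi_\pi$ its spherical vector with $W_0(\phi_\pi)=1$. This function is real and finitely supported, and
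\begin{equation}\label{eq:norm}
\langle\phi_\pi,\phi_\pi\rangle=2q^{2g_k-2}L(1,\pi,\Ad).
\end{equation}
Indeed, the integral of $\phi_\pi^2$ against the spherical Eisenstein series of $G$ unfolds to $q^{(g_k-1)(2s-1)}L(s,\pi\times\pi)/\zeta(2s)$, and that series has residue $q^{1-g_k}\operatorname{Res}_{s=1}\zeta(s)/(2\zeta(2))$ at $s=1$.

By Drinfeld's theorem (cf.\ \cite{LLaf}), there is an irreducible representation $\sigma_\pi\colon\pi_1(X)\to\SL_2(\overline{\mathbb Q}_\ell)$, pure of weight $0$, with $\Tr\sigma_\pi(\Fr_v)=q_v^{-1/2}\lambda_\pi(h_v)$.

\begin{lem}\label{lem:places}
Let $\Sigma$ be a finite set of places.
\begin{itemize}
\item[(1)] There are linearly equivalent places $v,v'\notin\Sigma$ with $\lambda_\pi(h_v)\ne\lambda_\pi(h_{v'})$. In particular $\lambda_\pi(h_v)\neq 0$ for places of arbitrarily large degree.
\item[(2)] If $\pi\otimes\chi_K\not\cong\pi$, there is $v\notin\Sigma$ inert in $K$ with $\lambda_\pi(h_v)\ne0$.
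\end{itemize}
\end{lem}

\begin{proof}
As $\sigma_\pi$ is irreducible, some $\gamma$ in the commutator subgroup of $\pi_1(X)$ has $\Tr\sigma_\pi(\gamma)\ne2$. By the Chebotarev theorem, there are $v,v'\notin\Sigma$ of the same degree whose Frobenius classes are those of $\gamma$ and $1$ in any prescribed finite quotient of $\pi_1(X)$. For a large enough quotient the two traces differ, and $v-v'$ is trivial in the finite group $\Pic^0(X)$ by class field theory. This proves (1). Part (2) is strong multiplicity one.
\end{proof}

\subsection{Quadratic bundles}\label{sec:quad}
A \emph{quadratic bundle} of rank $n$ is a vector bundle $\Ecal$ of rank $n$ on $X$ with a quadratic form $T$ valued in a line bundle $M$. We always work modulo the twisting action $(\Ecal,M)\mapsto(\Ecal\otimes L,M\otimes L^2)$ of the Picard stack, and we denote the whole datum by $T$. It is \emph{non-singular} if $\det T\ne0$, and \emph{primitive} if $T$ is non-zero on every fiber of $\Ecal$. For $n=3$, $\det T$ is a section of a line bundle of degree
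$$d(T):=3\deg M-2\deg\Ecal.$$

For a tuple $\bD=(D_1,\dots,D_n)$ of effective divisors, let $\Tcal(\bD)$ be the groupoid of quadratic bundles with a splitting $\Ecal=L_1\oplus\dots\oplus L_n$ such that $T|_{L_i}\in H^0(M\otimes L_i^{-2})$ has divisor $D_i$. It is finite, because $\Pic(X)/2\Pic(X)$ and $\Pic(X)[2]$ are finite. For $n=3$ its objects have $d(T)=\sum_i\deg D_i$, and they are primitive if the $D_i$ are disjoint.

Let $T$ be non-singular and primitive of rank $3$, and let $v$ be a place. After scaling by a unit, $T$ is the reduced norm on a lattice $O_v+O_v\alpha_1+O_v\alpha_2$ in a quaternion algebra $B_v$, where
\begin{equation}\label{eq:normal}
\alpha_1^2=\epsilon_1\varpi_v^a,\quad\alpha_2^2=\epsilon_2\varpi_v^b,\quad\alpha_1\alpha_2=-\alpha_2\alpha_1,\quad 0\le a\le b,\quad\epsilon_i\in O_v^\times.
\end{equation}
Put $\eta_v=1$ if $B_v$ is split and $\eta_v=-1$ otherwise. Put $\xi_v=1$ if $\epsilon_1$ is a square and $\xi_v=-1$ otherwise. Define
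\begin{equation}\label{eq:siegel}
P_v(T;u):=\sum_{0\le j<a/2}q_v^j\big(u^{2j}+\eta_vu^{a+b-2j}\big)+q_v^{a/2}u^a\sum_{i=0}^{b-a}(\xi_vu)^i,
\end{equation}
where the last term is omitted if $a$ is odd, and set
$$J_T(s):=q^{d(T)s}\prod_vP_v(T;q_v^{-2s}).$$
For even $a$ we have $\eta_v=\xi_v^{\,b}$. Hence $P_v(T;u)=\eta_vu^{a+b}P_v(T;u^{-1})$ in all cases. Since $\prod_v\eta_v=1$, the function $J_T(s)$ is a Laurent polynomial in $q^s$ with $J_T(-s)=J_T(s)$.

\section{Siegel-Eisenstein series}\label{sec:eis}

\subsection{Non-singular Fourier coefficients}
Let $P$ be the Siegel parabolic subgroup of $\GSp_6$. It consists of the products $\nfk(x)\mfk(A,\nu)$, where
$$\nfk(x)=\begin{pmatrix}I_3&x\\0&I_3\end{pmatrix},\quad x\in\Sym_3,\qquad\mfk(A,\nu)=\begin{pmatrix}A&0\\0&\nu\,{}^tA^{-1}\end{pmatrix}.$$
Let $\Phi_s$ be the right $\GSp_6(\OO)$-invariant function with
$$\Phi_s(\nfk(x)\mfk(A,\nu))=y^{s+1},\qquad y:=|\det A|^2|\nu|^{-3}.$$
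For $\operatorname{Re}(s)$ large, put
$$\widetilde E(g,s):=\zeta(2s+2)\zeta(4s+2)\sum_{\gamma\in P(k)\backslash\GSp_6(k)}\Phi_s(\gamma g).$$
For $\beta\in\Sym_3(k)$, let $\widetilde E_\beta$ be its Fourier coefficient for the character $\psi(\Tr\beta x)$. The form $\beta$, on the lattice $A\OO^3$ and with values in $\nu\delta^{-1}\OO$, has matrix $T=\delta\nu^{-1}\,{}^tA\beta A$. By right invariance, $\widetilde E_\beta(\mfk(A,\nu),s)=0$ unless $T$ is integral, that is, unless $T$ is a quadratic bundle.

\begin{lem}\label{lem:fourier}
If $T$ is integral, non-singular and primitive, then
$$\widetilde E_\beta(\mfk(A,\nu),s)=q^{-d(T)}q^{-6(g_k-1)s}J_T(s).$$
\end{lem}

\begin{proof}
Let $w=\left(\begin{smallmatrix}0&I_3\\-I_3&0\end{smallmatrix}\right)$, and give $\Sym_3(O_v)$ volume $1$. The explicit formula for the ternary Siegel series says that
\begin{equation}\label{eq:kit}
\int_{\Sym_3(k_v)}\Phi_s(w\nfk(x))\psi_0(-\Tr Tx)\,dx=\frac{P_v(T;q_v^{-2s})}{\zeta_v(2s+2)\zeta_v(4s+2)}.
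\end{equation}
It is due to Kitaoka \cite{Kit} over $\mathbb Q_p$; see \cite{IK} for all $p$-adic fields. It holds over $k_v$ as well. Indeed, for large integers $s$ the integral is the density of representations of $T$ by the split form of rank $4s+4$. This depends only on $T$ over $O_v/\varpi_v^N$ for a large $N$, and that ring is also a quotient of a $p$-adic ring of integers.

For non-singular $\beta$, the coefficient $\widetilde E_\beta$ unfolds to an integral over $\Sym_3(\AA)$ (cf.\ \cite[Lemma 4.1]{Wei2}), for a measure giving $\Sym_3(\OO)$ volume $q^{6-6g_k}$. Moving $\mfk(A,\nu)$ to the left contributes $y^{-s-1}$, and the change of variables contributes $y^2$. Hence the coefficient is $q^{6-6g_k}y^{1-s}\prod_vP_v(T;q_v^{-2s})$. Finally $|\delta|^3y=|\det T|=q^{-d(T)}$.
\end{proof}

\subsection{Garrett's integral}
Let $\bH$ be the quotient of $\{(g_i)\in\GL_2^3:\det g_1=\det g_2=\det g_3\}$ by the diagonal scalars. It embeds in $\mathrm{PGSp}_6$, with $g_i$ acting on the coordinates $i$ and $i+3$. The natural map $\bH\to G^3$ is an isogeny. Restrict $\widetilde E(\cdot,s)$ to $\Bun_\bH(\FF_q)$, and integrate it along the finite fiber groupoids of $\Bun_\bH(\FF_q)\to\Bun_{G^3}(\FF_q)$. We call the resulting function $\mathcal K_s$. Put $\phi_\Pi=\phi_{\pi_1}\otimes\phi_{\pi_2}\otimes\phi_{\pi_3}$.

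\begin{lem}\label{lem:garrett}
$\langle\mathcal K_s,\phi_\Pi\rangle=q^{2(g_k-1)s}L(s+1/2,\pi_1\times\pi_2\times\pi_3)$.
\end{lem}

\begin{proof}
The left side is the integral of $\widetilde E\cdot\phi_\Pi$ over $\bH(k)\backslash\bH(\AA)$. We recall its evaluation (cf.\ \cite{Gar}, \cite{PSR}, \cite{Ike}, and \cite{Wei1} for function fields) in order to fix the constant. Let $N^0\subset\bH$ be the group of upper unipotent triples whose entries have sum $0$. Let $\gamma_0\in\mathrm{Sp}_6(\FF_q)$ represent the Lagrangian of row vectors $(x,x,x,y_1,y_2,y_3)$ with $\sum y_i=0$. The integral unfolds to
$$\zeta(2s+2)\zeta(4s+2)\,q^{2g_k-2}\int_{N^0(\AA)\backslash\bH(\AA)}\Phi_s(\gamma_0g)W(g)\,dg.$$
Here $W$ is the $\psi$-Whittaker function of $\phi_\Pi$, the group $N^0(\OO)$ has volume $1$, and $q^{2g_k-2}$ is the volume of $N^0(k)\backslash N^0(\AA)$. For the spherical $\psi_0$-Whittaker function with value $1$ at the identity, the local integral is
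$$L_v(s+1/2,\pi_1\times\pi_2\times\pi_3)\big/\big(\zeta_v(2s+2)\zeta_v(4s+2)\big)$$
by \cite[Theorem 3.1]{PSR}. Left translation by $\diag(\delta^{-1},1)$ in all three factors turns $W$ into the product of these functions. It multiplies $\Phi_s(\gamma_0\,\cdot)$ by $|\delta|^{-s-1}$ and the measure by $|\delta|^2$. The total constant is $q^{2g_k-2}|\delta|^{1-s}=q^{2(g_k-1)s}$.
\end{proof}

For $f_1,f_2,f_3\in\Hcal$, write $f_1\otimes f_2\otimes f_3=\sum_\bD c_\bD\, h_{D_1}\otimes h_{D_2}\otimes h_{D_3}$. Set
$$C_\Pi:=\frac{q^{6-6g_k}}{8\prod_iL(1,\pi_i,\Ad)},$$
which equals $\langle\phi_\Pi,\phi_\Pi\rangle^{-1}$ by \eqref{eq:norm}.

\begin{prop}\label{prop:analytic}
Suppose that each $f_i$ acts on finitely supported functions on $\Bun_G(\FF_q)$ as the orthogonal projection onto $\CC\phi_{\pi_i}$. Suppose also that every $T\in\Tcal(\bD)$ with $c_\bD\ne0$ is non-singular and primitive. Then
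$$\sum_\bD c_\bD\int_{T\in\Tcal(\bD)}J_T(s)=C_\Pi\,\widetilde L(s+1/2,\Pi).$$
\end{prop}

\begin{proof}
We first compute the Whittaker coefficient $W_\bD(\mathcal K_s)$ in the three variables. It is an average over the Borel bundles of $G^3$ with torus bundle $(\delta^{-1}t_{D_i})_i$. As $\bH\to G^3$ is a central isogeny, lifting such a bundle to $\bH$ is the same as lifting its torus bundle. A lift is represented by $\mfk(A,\nu)$ with $A=\diag(a_i)$, together with $t_i\in k^\times$ such that $\delta t_ia_i^2/\nu$ has divisor $D_i$. Its contribution is
$$\int_{(k\backslash\AA)^3}\widetilde E\big(\nfk(\diag(x_i))\mfk(A,\nu),s\big)\psi\Big(-\sum_it_ix_i\Big)dx=\sum_{\beta:\ \beta_{ii}=t_i}\widetilde E_\beta(\mfk(A,\nu),s).$$
The pairs consisting of a lift and a $\beta$ with $T$ integral form exactly the groupoid $\Tcal(\bD)$. By \eqref{eq:whit} and Lemma~\ref{lem:fourier},
$$W_0\big((f_1\otimes f_2\otimes f_3)\mathcal K_s\big)=q^{-6(g_k-1)s}\sum_\bD c_\bD\int_{\Tcal(\bD)}J_T(s).$$
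On the other hand, the Hecke operators are self-adjoint. Pairing with finitely supported functions therefore gives $(f_1\otimes f_2\otimes f_3)\mathcal K_s=C_\Pi\langle\mathcal K_s,\phi_\Pi\rangle\phi_\Pi$. Now apply Lemma~\ref{lem:garrett}.
\end{proof}

\section{Algebro-geometric aspects}\label{sec:geo}

Fix an even integer $r\ge0$. We construct the special cycles as derived stacks, following the method of \cite{FYZ2}. Thus fiber products and zero loci in this section are derived. For a quasi-smooth Deligne-Mumford stack $Z$, we write $[Z]$ for its virtual class. These classes are compatible with \'etale pullback, and with refined pullback along morphisms of smooth Deligne-Mumford stacks (cf.\ \cite{BF}).

\subsection{Shtukas and special cycles}
Let $\Ycal$ be a stack with a self-correspondence $\Hk(\Ycal)$. Denote by $\Hk^r(\Ycal)$ the $r$-fold composite, and by $\Sht(\Ycal)$ its pullback along $(\mathrm{id},\Fr)\colon\Ycal\to\Ycal\times\Ycal$.

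For $\Bun_G$, we take the correspondence which chooses a point $x\in X$ and a line $l\subset\Fcal|_x$, and replaces the rank $2$ bundle $\Fcal$ by the preimage of $l$. Then $S:=\Sht(\Bun_G)$ is a Deligne-Mumford stack, separated and smooth of relative dimension $r$ over $X^r$ (cf.\ \cite[\S5]{YZ1}). For $\Bun_G\times\Bun_G$ we modify both bundles at the same point, so that $\Sht(\Bun_G\times\Bun_G)=S^2$.

For rank $2$ bundles $\Fcal$ and $\Fcal'$, the determinant is a non-degenerate quadratic form on $V=\mathcal{H}om(\Fcal,\Fcal')$ with values in $M=\det\Fcal'\otimes\det\Fcal^{-1}$. Let $\Wcal_n$ be the stack of tuples $(\Fcal,\Fcal',\Ecal,\mu)$, where $\Ecal$ has rank $n$ and $\mu\colon\Ecal\to V$, modulo twisting to $(\Fcal\otimes L,\Fcal'\otimes L',\Ecal\otimes L^{-1}\otimes L')$. We regard it as the total space of $R\Gamma(X,\Ecal^\vee\otimes V)$. Let $\Qcal_n$ be the stack of quadratic bundles of rank $n$, with the analogous derived structure. The rule $T=\det\circ\mu$ defines a map $\Wcal_n\to\Qcal_n$.

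Let $Q=\PP(\Fcal)\times\PP(\Fcal')$ be the bundle over $X\times\Wcal_n$ of pairs of lines $(l,l')$. Define $\Hk(\Wcal_n)\subset Q$ by the condition $\mu(\Ecal)l\subset l'$, that is, as the zero locus of a section of
\begin{equation}\label{eq:N}
\Ncal:=\Ecal^\vee\otimes\mathcal{H}om(l,\Fcal'/l').
\end{equation}
If $V_1$ is the bundle of homomorphisms between the modified bundles, then $\Hk(\Wcal_n)$ is the total space of $R\Gamma(X,\Ecal^\vee\otimes(V\cap V_1))$. It is therefore a symmetric self-correspondence of $\Wcal_n$ over $\Qcal_n$. Its projections are quasi-smooth of relative dimension $3-n$.

Frobenius acts by zero on cotangent complexes. Hence $\Sht(\Wcal_n)$ is quasi-smooth of dimension $(3-n)r$, and it maps to the Frobenius fixed points of $\Qcal_n$, which form the discrete groupoid $\Qcal_n(\FF_q)$. The fiber over $T$ is the \emph{special cycle} $Z_T\to S^2$.

For $n=1$, the groupoid $\Tcal(D)$ is a single point. The corresponding special cycle $\Gamma_D$ classifies isogenies of shtukas whose determinant has divisor $D$. By \cite[\S5.3]{YZ1}, its two projections to $S$ are proper and its fibers over $X^r$ have dimension $r$. Thus $[\Gamma_D]$ is the ordinary fundamental cycle. By the same reference, $h_D\mapsto[\Gamma_D]$ extends to an algebra homomorphism $f\mapsto\Gamma(f)$ from $\Hcal$ to the correspondences of $S$ over $X^r$. These correspondences are symmetric.

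The $n$-th fiber power of $\Wcal_1$ over $\Bun_G\times\Bun_G$ is $\Wcal_n$ with a splitting of $\Ecal$, and the same holds for the correspondences. Since fiber products commute with each other,
$$\Gamma_{D_1}\times_{S^2}\dots\times_{S^2}\Gamma_{D_n}=\coprod_{T\in\Tcal(\bD)}Z_T/\Aut(T).$$
In particular, when $n=3$ and all these $Z_T$ are proper, the intersection number in $S^2$ is
\begin{equation}\label{eq:triple}
\Gamma_{D_1}\cdot\Gamma_{D_2}\cdot\Gamma_{D_3}=\int_{T\in\Tcal(\bD)}\deg[Z_T].
\end{equation}

\subsection{The degree as a trace}
Let $\Mcal\subset\Wcal_3$ and $\Acal\subset\Qcal_3$ be the open substacks where $T$ is non-singular.

\begin{lem}\label{lem:smooth}
The stacks $\Mcal$ and $\Acal$ are smooth, and $\Mcal\to\Acal$ is representable and proper. The fiber $\Mcal_T$ is the projective scheme of self-dual lattices containing $\Ecal$ in the generic fiber of $T\oplus\langle\det T\rangle$.
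\end{lem}

\begin{proof}
Each of the two stacks is open in the stack of maps from $X$ to a quotient $R/H$ of a representation by a smooth group. Here $R$ is $\Mat_2^{\oplus3}$ or $\Sym_3$. The tangent complex is $R\Gamma(X,[\operatorname{Lie}H\to R])$, with $R$ in degree $0$. As $q$ is odd, $\operatorname{Lie}H\to R$ is surjective wherever $\det T\ne0$. Its cokernel on $X$ is thus torsion, so $H^1$ vanishes and both stacks are smooth.

The orientation $\det V=M^2$ gives a cross product $\det\Ecal\otimes M^{-1}\to V$, orthogonal to $\Ecal$ and of norm $\det T$. Thus $V$ is a self-dual lattice between $\Ecal^+=\Ecal\oplus(\det\Ecal\otimes M^{-1})$ and the dual of $\Ecal^+$. Conversely, such a lattice inherits an orientation from $\Ecal^+$. It then comes from a pair $(\Fcal,\Fcal')$, unique up to a common twist, because $\mathrm{GSO}_4=(\GL_2\times\GL_2)/\GG_m$. These lattices form a closed subscheme of a relative Quot scheme. A self-dual lattice containing $\Ecal$ contains $\Ecal^+$, again by the cross product.
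\end{proof}

Fix $T\in\Acal(\FF_q)$, and restrict $Q$ and $\Ncal$ to $X\times\Mcal_T$. Let $C\subset Q$ be the zero locus and $e\in H^6_C(Q)$ the localized Euler class. Let $p\colon Q\to\Mcal_T$ be the projection, which is smooth and proper of relative dimension $3$, and let $p'\colon C\to\Mcal_T$ be the modification map. Define
$$\Theta\colon H^*(\Mcal_T)\to H^*(\Mcal_T),\qquad\Theta(w):=p_*(e\cup p'^*w).$$
This operator preserves degrees and commutes with the geometric Frobenius.

\begin{prop}\label{prop:lef}
$Z_T$ is proper, and $\deg[Z_T]=\sum_j(-1)^j\Tr(\Theta^r\circ\Fr,H^j(\Mcal_T))$.
\end{prop}

\begin{proof}
The scheme underlying $Z_T$ is closed in the $r$-fold composite of $C$, so it is proper. Choose a smooth map from a separated scheme $U$ of finite type to $\Acal$, with a point $u\in U(\FF_q)$ above $T$. Then $\Mcal_U$ is smooth, and proper over $U$. The class $[Z_T]$ is the part above $u$ of the refined intersection of $[\Hk^r(\Mcal_U)]$ with the graph of Frobenius. By the Lefschetz formula \cite[Proposition A.12]{YZ1}, its degree is the trace of $[\Hk^r(\Mcal_U)]\circ\Fr$ on the cohomology of the fiber at $u$.

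The correspondence $[\Hk^r(\Mcal_U)]$ is the $r$-th power of $[\Hk(\Mcal_U)]$, which is the localized Euler class of \eqref{eq:N}. That class and the map $p_*$ commute with base change. Hence $[\Hk(\Mcal_U)]$ acts on the fiber by $\Theta$.
\end{proof}

\section{Derivatives of non-singular Fourier coefficients}\label{sec:der}

In this section $T$ is non-singular and primitive of rank $3$, and $d=d(T)$. We work over $\overline\FF_q$ and give $\Mcal_T$ its reduced structure.

\subsection{The local factors}
By Lemma~\ref{lem:smooth}, $\Mcal_T=\prod_xY_x$, where $x$ runs over the zeros of $\det T$ and $Y_x$ is the variety of local self-dual lattices containing $\Ecal$. The determinant has rank $2$ on the hyperplane of maps carrying $l$ into $l'$. Hence $C$ lies over the zeros of $\det T$. Near such a point $x$, the section of $\Ncal$ is pulled back from $Y_x$, and the modification changes only that factor. Therefore
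\begin{equation}\label{eq:sum}
\Theta=\sum_x\Theta_x\quad\text{on}\quad H^*(\Mcal_T)=\bigotimes_xH^*(Y_x),
\end{equation}
where $\Theta_x$ acts on the factor $H^*(Y_x)$.

Fix $x$. Let $O=\overline\FF_q[[\varpi]]$ be its completed local ring, and take $\alpha_1,\alpha_2\in\Mat_2(O[1/\varpi])$ as in \eqref{eq:normal}. The self-dual lattices containing $1$ are the maximal orders $\End(\Lambda)$. Thus $Y=Y_x$ is the locus of classes $\Lambda$ stable under $\alpha_1$ and $\alpha_2$ in the affine Grassmannian of $G$. We view its points as vertices of the Bruhat-Tits tree. The two types of vertices divide $Y$ into open and closed parts $Y^\pm$. Let $c_x\in H^2(Y)$ be the class of the ample generator of the Picard group on each component of the affine Grassmannian.

The equation of $C$ attached to the vector $1$ cuts out $l=l'$ transversally. If $l$ is spanned by $\mathbf v$, the other two equations are
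\begin{equation}\label{eq:local}
\det\nolimits_\Lambda(\mathbf v,\alpha_1\mathbf v)=\det\nolimits_\Lambda(\mathbf v,\alpha_2\mathbf v)=0.
\end{equation}
The map $p'$ sends $(\Lambda,l)$ to the corresponding neighbor of $\Lambda$. In particular $\Theta_x$ exchanges $H^*(Y^+)$ and $H^*(Y^-)$.

Put $m=\lfloor a/2\rfloor$ and $\alpha_i'=\varpi^{-m}\alpha_i$. Put $n=b-a$ if $a$ is even, and $n=1$ if $a$ is odd.

\begin{lem}\label{lem:tree}
The vertices stable under $\alpha_1'$ and $\alpha_2'$ form a path $\Lambda_0,\dots,\Lambda_n$, and $Y$ consists of the vertices within distance $m$ of this path. The non-zero cohomology groups of $Y$ are as follows.
\begin{itemize}
\item[(1)] For $0\le j<a/2$, the two classes $c_x^j|_{Y^\pm}$ form a basis of $H^{2j}(Y)$.
\item[(2)] For $a=2m$, the dual of $H^{2m}(Y)$ has the basis $[Y_0],\dots,[Y_n]$. Here $Y_i$ is the Schubert variety of vertices whose distance from $\Lambda_i$ is at most $m$ and congruent to $m$ modulo $2$.
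\end{itemize}
\end{lem}

\begin{proof}
If $a$ is even, we may take $\alpha_1'=\diag(1,-1)$ and $\alpha_2'$ antidiagonal with square $\varpi^n$. This gives a path of length $n$. If $a$ is odd, $\alpha'_1$ is a uniformizer of a ramified quadratic extension, and its stable lattices are the fractional ideals. These give two adjacent vertices. Both are stable under $\alpha_2'$, which is the conjugation followed by multiplication by an integer of the extension.

For a traceless $\alpha$ with $0\ne\alpha^2\in O$, the stable vertices form a tube around an apartment or an edge. Multiplying $\alpha$ by $\varpi$ increases the radius by one (cf.\ \cite[\S2]{KR}). When two subtrees meet, the distance to their intersection is the maximum of the distances to each. This gives the description of $Y$.

Extend the path to an apartment $(\Lambda_i)_{i\in\mathbb Z}$. Let $R_i$ be the orbit of $\Lambda_i$ under the unipotent group fixing the end $+\infty$. The vertices of $R_i$ whose ray to $+\infty$ passes through $\Lambda_{i+t}$ form an affine space of dimension $t$. Those whose ray first meets the apartment there are at distance $\max(t,-i,2t+i-n)$ from the path. So $Y\cap R_i$ is an affine space of dimension $m$ for $-m\le i\le n-m$, and of dimension $\lfloor(m+n-i)/2\rfloor$ for $n-m<i\le n+m$. It is empty otherwise. Hence $Y$ is paved by $n+1$ cells of dimension $m$ and two cells of each smaller dimension. This proves (2), and shows that $H^{2j}(Y)$ has dimension $2$ in case (1). In that case both $Y^+$ and $Y^-$ contain a Schubert variety of dimension at least $j$, so $c_x^j$ is non-zero on each.
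\end{proof}

\subsection{Computing $\Theta_x$}

\begin{lem}\label{lem:chern}
$\Theta_x(c_x^j)=(a+b-4j)\,c_x^j$ for every $j\ge0$.
\end{lem}

\begin{proof}
The value of $\Theta_x(1)$ at $\Lambda$ is the Euler characteristic of the Koszul complex of the two binary quadratic forms \eqref{eq:local} on $\PP^1_O$. This is the valuation of their resultant. The resultant is a unit times $\alpha_1^2\alpha_2^2$, so $\Theta_x(1)=a+b$.

For general $j$ we compute globally. On a connected component of $\Mcal_T$, choose universal bundles $\Fcal$ and $\Fcal'$ which have constant determinant and are constant away from the zeros of $\det T$. Let $\omega\in H^2(X)$ be the class of a point, and put $c=\sum_xc_x$. The second Chern classes are supported on finitely many fibers over $X$, so they are multiples of $\omega$. By Riemann-Roch for the determinant of cohomology, $c_2(\Fcal)=c_2(\Fcal')=\omega c$.

Let $z,z'\in H^2(Q)$ be half the first Chern classes of the relative tangent bundles of $\PP(\Fcal)$ and $\PP(\Fcal')$. Then
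$$z^2=z'^2=-\omega c,\qquad c_1\big(\mathcal{H}om(l,\Fcal'/l')\big)=z+z'+\tfrac12(\deg M)\omega.$$
It follows that
$$c_3(\Ncal)=(z+z')^3+\tfrac d2\,\omega(z+z')^2=\omega\big(d\,zz'-4c(z+z')\big).$$
The class $p'^*c$ extends from $C$ to $Q$, as the integral over $X$ of $c_2-c_1^2/4$ of the modified bundle. Since $c_3(\Ncal)$ is a multiple of $\omega$, we may restrict to the fiber $\Mcal_T\times\PP^1\times\PP^1$ of $Q$ over a general point of $X$. There the extended class is $c+z$. Hence
$$\Theta(c^j)=\int_{\PP^1\times\PP^1}(c+z)^j\big(d\,zz'-4c(z+z')\big)=(d-4j)\,c^j.$$
Restrict this identity to $Y_x$ times a point in the other factors. By \eqref{eq:sum} and the case $j=0$, the left side becomes $\Theta_x(c_x^j)+(d-a-b)c_x^j$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:kac}
If $a=2m$, the transpose of $\Theta_x$ sends $[Y_i]$ to $i\,[Y_{i-1}]+(n-i)\,[Y_{i+1}]$.
\end{lem}

\begin{proof}
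We must push forward by $p'$ the localized Euler class over $Y_i$. The coefficient of $[Y_{i'}]$ can be read off above a general point of $Y_{i'}$. If $m\ge1$, such a point has exactly one neighbor in $Y$. That neighbor is at distance $m-1+|i-i'|$ from $\Lambda_i$, so it lies in $Y_i$ exactly when $i'=i\pm1$. If $m=0$, it is clear that only $i'=i\pm1$ contribute. By symmetry it suffices to treat $i'=i+1$.

After scaling $\alpha_1,\alpha_2$ by units, choose a basis $\mathbf v_1,\mathbf v_2$ of $\Lambda_i$ with $\Lambda_{i+1}=\langle\mathbf v_1,\varpi\mathbf v_2\rangle$ and
$$\alpha_1'=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\alpha_2'=\begin{pmatrix}0&\varpi^i\\\varpi^{n-i}&0\end{pmatrix}.$$
Put $w=w_0+w_1\varpi+\dots+w_m\varpi^m$ and $\mathbf v=\mathbf v_1+w\mathbf v_2$. The lattice $\Lambda=\langle\mathbf v,\varpi^m\mathbf v_2\rangle\in Y_i$, the line spanned by $\mathbf v$, and the position of the leg give a smooth chart with coordinates $w_0,\dots,w_m,\varpi$. In this chart the equations \eqref{eq:local} are $-2w=0$ and $\varpi^{n-i}-\varpi^iw^2=0$. They define the locus $w_0=\varpi=0$, of the expected dimension, with multiplicity $n-i$. The map $p'$ sends this locus isomorphically onto the open set of lattices $\langle\mathbf v,\varpi^{m+1}\mathbf v_2\rangle$ in $Y_{i+1}$.
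\end{proof}

This matrix is the sum of the raising and lowering operators of $\mathfrak{sl}_2$ in its $(n+1)$-dimensional representation. The same operator appears for toric cycles in \cite{Shn}.

\begin{thm}\label{thm:GK}
Let $T$ be a non-singular primitive quadratic bundle of rank $3$. Then $\Tr(q^{s\Theta}\circ\Fr,H^*(\Mcal_T))=J_T(s)$. Consequently
$$\deg[Z_T]=(\ln q)^{-r}J_T^{(r)}(0).$$
\end{thm}

\begin{proof}
There is no odd cohomology, and Frobenius permutes cyclically the factors in \eqref{eq:sum} above a place $v$. The trace is therefore the product over $v$ of $\Tr(q_v^{s\Theta_x}\circ\Fr_v,H^*(Y_x))$, with one $x$ above each $v$. On $H^{2j}(Y_x)$, the map $\Fr_v$ is $q_v^j$ times the permutation of the basis in Lemma~\ref{lem:tree} induced by the Galois action on the tree of $B_v$.

Let $j<a/2$. Frobenius preserves the types of vertices if $\eta_v=1$, and exchanges them if $\eta_v=-1$. By Lemma~\ref{lem:chern}, $\Theta_x$ is $a+b-4j$ times the exchange. The trace on $H^{2j}$ is thus
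$$q_v^j\big(q_v^{(a+b-4j)s}+\eta_vq_v^{-(a+b-4j)s}\big).$$

Let $a=2m$. Frobenius fixes the two eigenlines of $\alpha_1$ if $\xi_v=1$, and exchanges them if $\xi_v=-1$. Accordingly it fixes or reverses the path. Identify $[Y_i]$ with the monomial $\mathsf x^{n-i}\mathsf y^i$. By Lemma~\ref{lem:kac}, the transpose of $\Theta_x$ is $\mathsf y\partial_{\mathsf x}+\mathsf x\partial_{\mathsf y}$. On $(\mathsf x+\mathsf y)^{n-i}(\mathsf x-\mathsf y)^i$ it has eigenvalue $n-2i$, while the reversal has eigenvalue $(-1)^i$. The trace on $H^{2m}$ is thus $q_v^m\sum_{i=0}^n\xi_v^iq_v^{(n-2i)s}$.

By \eqref{eq:siegel}, these traces add up to $q_v^{(a+b)s}P_v(T;q_v^{-2s})$. This proves the first identity. Differentiating it $r$ times at $s=0$ and using Proposition~\ref{prop:lef} gives the second.
\end{proof}

\section{Cuspidal cohomology of shtukas}\label{sec:cusp}

Let $\bA$ be the direct image with compact support of the constant sheaf along $S\to X^r$. It is a bounded ind-object of the constructible derived category, indexed by the open substacks of finite type. We have $H_c^*(S^n)=H^*(X^r,\bA^{\otimes n})$. The algebra $\Hcal$ acts on $\bA$ through the correspondences $\Gamma(f)$. Cup product followed by integration gives a pairing $\mathsf b\colon\bA\otimes\bA\to\CC[-2r]$, for which $\Hcal$ is self-adjoint. By the projection formula,
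\begin{equation}\label{eq:proj}
\int_{\Gamma(f)}w=\int_{X^r}\mathsf b\big((f\otimes1)w\big),\qquad w\in H_c^{4r}(S^2).
\end{equation}

Let $\HH_r$ be the total cohomology of the geometric generic fiber of $\bA$, graded so that the middle degree is $0$. Thus $\HH_0$ is the space of finitely supported functions on $\Bun_G(\FF_q)$. We use the following results of V.~Lafforgue and Xue.

\begin{itemize}
\item[(F1)] (cf.\ \cite{Xue2}) The cohomology sheaves of $\bA$ are ind-lisse on $X^r$. The Galois action and the partial Frobenius maps define an action of $\Weil(X)^r$ on $\HH_r$, which commutes with $\Hcal$.
\item[(F2)] (cf.\ \cite{Xue1}, and also \cite[\S7]{YZ1}) The constant term map on $\HH_r$ is $\Hcal$-linear and has a finite dimensional kernel $\HH_r^{\rm cusp}$. On its target $h_v$ acts by $\tau_v+q_v\tau_v^{-1}$, where $\tau_v$ is the twist of rank one shtukas by $\mathcal O_X(v)$.
\item[(F3)] (cf.\ \cite[\S\S4--5]{VLaf}) For $r\ge2$, fusion of the first two legs makes the endomorphisms of the $\SL_2$-module $\mathrm{St}\otimes\mathrm{St}=\Sym^2\oplus\mathbf 1$ act on $\HH_r$. The flip gives an involution $\iota$ which exchanges the actions of the first two factors of $\Weil(X)^r$. The summand $\mathbf 1$ gives graded $\Hcal$-linear creation and annihilation maps $\mathcal C^\sharp\colon\HH_{r-2}\to\HH_r$ and $\mathcal C^\flat\colon\HH_r\to\HH_{r-2}$. They are adjoint for $\mathsf b$ up to a non-zero scalar, and $\iota=1$ on $\ker\mathcal C^\flat$.
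\item[(F4)] (cf.\ \cite[\S\S6--7]{VLaf}) For the first factor of $\Weil(X)^r$, one has the Eichler-Shimura relation $\Fr_v+\Fr_v^{-1}=q_v^{-1/2}h_v$.
\end{itemize}

\begin{prop}\label{prop:projector}
Let $\pi$ be an everywhere unramified cuspidal representation of $G(\AA)$, and let $\Sigma$ be a finite set of places. There is $f\in\Hcal$, prime to $\Sigma$, with the following properties.
\begin{itemize}
\item[(1)] It acts on $\HH_0$ as the orthogonal projection onto $\CC\phi_\pi$.
\item[(2)] It acts on $\bA$ as an idempotent with image $\Vcal_\pi[-r]$. Here $\Vcal_\pi$ is a local system of finite rank on which $\Hcal$ acts by $\lambda_\pi$ and $\mathsf b$ is perfect.
\end{itemize}
\end{prop}

We call such an $f$ a \emph{$\pi$-projector}. The use of fusion below is close to the method of Drinfeld and Lafforgue-Zhu \cite{LZ}. Perfectness results of this kind, for geometrically irreducible parameters, were obtained by categorical methods in \cite{Wa1} and \cite{Wa2}.

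\begin{proof}
Let $\HH_{r,\pi}$ be the space of classes which, for almost every $v$, are killed by a power of $h_v-\lambda_\pi(h_v)$. If $v$ and $v'$ are linearly equivalent, then $h_v-h_{v'}$ maps $\HH_r$ into $\HH_r^{\rm cusp}$ by (F2). So Lemma~\ref{lem:places}(1) gives $\HH_{r,\pi}\subset\HH_r^{\rm cusp}$. Hence $\HH_{r,\pi}$ is the sum of the generalized eigenspaces in $\HH_r^{\rm cusp}$ whose characters agree with $\lambda_\pi$ on almost all $h_v$. By strong multiplicity one, $\HH_{0,\pi}=\CC\phi_\pi$.

We claim that for $r\ge2$, a $\Weil(X)^r$-stable subspace $R\subset\HH_{r,\pi}$ killed by $\mathcal C^\flat$ is zero. By (F3), the first two factors of $\Weil(X)^r$ act on $R$ in the same way. As they commute, the first factor acts through an abelian group. If $R\ne0$, this factor has an eigenvector, whose character $\chi$ is a character of $\Pic(X)$. By (F4), $\lambda_\pi(h_v)=q_v^{1/2}(\chi(v)+\chi(v)^{-1})$ for almost all $v$. This contradicts Lemma~\ref{lem:places}(1), and the claim follows.

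We now show, by induction on $r$, that the following subspaces of $\HH_{r,\pi}$ vanish:
\begin{itemize}
\item the part of non-zero degree;
\item the image of $h-\lambda_\pi(h)$, for each $h\in\Hcal$;
\item the radical of $\mathsf b$.
\end{itemize}
Each of them is stable under $\Weil(X)^r$. For the radical this holds because the partial Frobenius maps are universal homeomorphisms of the generic fiber, so that they preserve $\mathsf b$ up to scalars. By (F3), $\mathcal C^\flat$ maps each subspace into the corresponding one for $r-2$, which is zero. The claim completes the induction.

Take $v,v'\notin\Sigma$ as in Lemma~\ref{lem:places}(1). Every character in $\HH_r^{\rm cusp}\oplus\HH_0^{\rm cusp}$ other than $\lambda_\pi$ differs from $\lambda_\pi$ at infinitely many places. So some $h$ prime to $\Sigma$ kills all their generalized eigenspaces and has $\lambda_\pi(h)\ne0$. A scalar multiple $f$ of $h\cdot(h_v-h_{v'})$ then projects $\HH_r\oplus\HH_0$ onto $\HH_{r,\pi}\oplus\HH_{0,\pi}$. By (F1), $f^2-f$ vanishes on the cohomology sheaves of $\bA$. As $\bA$ is bounded, $f^2-f$ is nilpotent on $\bA$. Replacing $f$ by a suitable polynomial in $f$ makes it idempotent on $\bA$ without changing its action on cohomology. Its image has a single cohomology sheaf, which is lisse with fiber $\HH_{r,\pi}$. The remaining assertions can be checked on that fiber.
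\end{proof}

Two $\pi$-projectors commute and each is the identity on the image of the other, so they define the same idempotent of $\bA$. Put $\bA_i=\Vcal_{\pi_i}[-r]$ and $\bA_\Pi=\bA_1\otimes\bA_2\otimes\bA_3$. The $\Pi$-eigenspace in $H_c^{4r}(S^3)$ is then
$$H_\Pi=H^{4r}(X^r,\bA_\Pi)=H^r(X^r,\Vcal_{\pi_1}\otimes\Vcal_{\pi_2}\otimes\Vcal_{\pi_3}).$$
It is finite dimensional, and the cup product is perfect on it by Poincar\'e duality on $X^r$. This justifies the definition of $\Delta^r_\Pi$ in the introduction. If the $f_i$ are $\pi_i$-projectors, the image of $\Delta^r_\Pi$ in ordinary cohomology is the class of the algebraic cycle $(f_1\otimes f_2\otimes f_3)\Delta^r$.

\section{Geometric interpretation of the derivatives of $\widetilde L(s,\Pi)$}\label{sec:main}

From now on, assume that $\pi_1,\pi_2,\pi_3$ have no common non-trivial quadratic self-twist. Let $K_0=k\FF_{q^2}$. After renumbering, we may assume that $\pi_1\otimes\chi_{K_0}\not\cong\pi_1$.

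\subsection{The choice of Hecke operators}

\begin{prop}\label{prop:choice}
There are $\pi_i$-projectors $f_i$ such that, whenever $D_i$ occurs in $f_i$ for $i=1,2,3$:
\begin{itemize}
\item[(1)] the $D_i$ are pairwise disjoint;
\item[(2)] every $T\in\Tcal(D_1,D_2)$ is anisotropic over $k\overline\FF_q$;
\item[(3)] every $T\in\Tcal(D_1,D_2,D_3)$ is non-singular and primitive.
\end{itemize}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:projector}, we can start with projectors satisfying (1). Let $v$ be a place not yet involved in any of them, with $\lambda_{\pi_i}(h_v)\ne0$. To \emph{insert $v$ in $f_i$} is to multiply $f_i$ by $h_v/\lambda_{\pi_i}(h_v)$. The result is again a $\pi_i$-projector, and (1) is preserved. Afterwards $\ord_vD_i=1$, and $\ord_vD_j=0$ for $j\ne i$.

We use the following parity condition. If $v$ is inert in $K$, the non-zero values of a binary form similar to the norm form of $K$ all have valuations of the same parity at $v$. So if $T\in\Tcal(D_1,\dots,D_n)$ has rank $2$, and its non-degenerate quotient is such a form, then all $\ord_vD_i$ have the same parity.

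\emph{Step 1.} There are finitely many everywhere unramified quadratic extensions $K/k$. For each of them choose $i$ with $\pi_i\otimes\chi_K\not\cong\pi_i$, taking $i=1$ for $K_0$. By Lemma~\ref{lem:places}(2), we can insert in $f_i$ a place inert in $K$.

\emph{Step 2.} Insert in $f_1$ a place $v_0$ whose degree exceeds $\deg D_1+\deg D_2$ for all pairs occurring so far. After this, $v_0$ accounts for more than half of the degree of each $D_1+D_2$. The operators $f_1$ and $f_2$ are now fixed.

Let $T\in\Tcal(D_1,D_2)$ have diagonal entries $t_1,t_2$ and off-diagonal entry $t_{12}\in H^0(N)$, where $N=M\otimes L_1^{-1}\otimes L_2^{-1}$. Suppose that $t_{12}^2-t_1t_2=w^2$ for a rational section $w$ of $N$. Then $w$ is regular, and $(t_{12}+w)(t_{12}-w)=t_1t_2$. This writes $D_1+D_2$ as a sum of two effective divisors of the same degree, which is impossible. So $T$ is similar to the norm form of a quadratic field $K_T$. By Step 1 and the parity condition, $K_T\ne K_0$. This proves (2).

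\emph{Step 3.} Only finitely many fields $K_T$ arise in Step 2. If such a field $K$ is ramified somewhere, then $\pi_3\otimes\chi_K$ is ramified, so it is not isomorphic to $\pi_3$. For each of these fields, insert in $f_3$ a place inert in it.

Let $T\in\Tcal(D_1,D_2,D_3)$. It is primitive by (1). If it were singular, its non-degenerate quotient would be generically isomorphic to its restriction to $L_1\oplus L_2$, which belongs to one of the fields of Step 2. A place inert in that field was inserted in Step 1 or Step 3. This contradicts the parity condition.
\end{proof}

\begin{lem}\label{lem:proper}
If $(D_1,D_2)$ satisfies {\rm(2)} of Proposition~\ref{prop:choice}, then the images of $\Gamma_{D_1}$ and $\Gamma_{D_2}$ in $S^2$ have an intersection which is proper over $\FF_q$.
\end{lem}

\begin{proof}
A geometric point of the intersection gives maps $\mu_i\colon L_i\to\mathcal{H}om(\Fcal,\Fcal')$ and a form $T$ in the finite groupoid $\Tcal(D_1,D_2)$. Let $\mu_1^\dagger$ be the adjugate of $\mu_1$. The traceless part of $\mu_1^\dagger\mu_2$ is a Higgs field $\theta\colon\Fcal\to\Fcal\otimes N$ with $\theta^2=t_{12}^2-t_1t_2$. It is compatible with the modifications and with Frobenius.

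By (2), the spectral curve defined by this equation is geometrically integral. The stack $\mathcal P_T$ of $G$-bundles with such a Higgs field is the stack of torsion-free rank one sheaves on that curve (cf.\ \cite{BNR}), modulo the Picard stack of $X$. The moduli space of such sheaves of a given degree is projective (cf.\ \cite{AK}). Twisting leaves only two degrees, and the stabilizers are $2$-torsion. So $\mathcal P_T$ is a proper Deligne-Mumford stack. The stack of chains of $r$ modifications inside $\mathcal P_T$ is then proper. So is its pullback along the graph of Frobenius of $\mathcal P_T$, which is a finite morphism.

Thus the first projection of the intersection lies in the images of finitely many proper stacks. Since $\Gamma_{D_1}\to S$ is proper and the intersection is closed, the lemma follows.
\end{proof}

\subsection{The main formula}

\begin{thm}\label{thm:main}
Let $r\geq0$ be even, and let $f_1,f_2,f_3$ be as in Proposition~\ref{prop:choice}. Then
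$$(\Delta^r_\Pi,\Delta^r_\Pi)=\Gamma(f_1)\cdot\Gamma(f_2)\cdot\Gamma(f_3)=C_\Pi\,(\ln q)^{-r}\,\widetilde L^{(r)}(1/2,\Pi).$$
\end{thm}

\begin{proof}
By Proposition~\ref{prop:choice}(3), equation \eqref{eq:triple} and Theorem~\ref{thm:GK}, the middle term is
$$(\ln q)^{-r}\sum_\bD c_\bD\int_{T\in\Tcal(\bD)}J_T^{(r)}(0).$$
The second equality therefore follows from Proposition~\ref{prop:analytic}.

For the first equality, let $\gamma_i\in H^{2r}(X^r,\bA_i\otimes\bA_i)\subset H_c^{2r}(S^2)$ be the tensor dual to the perfect pairing $\mathsf b$ on $\bA_i$. All shifts are even, so no signs occur. For $w\in H_c^{4r}(S^2)$, equation \eqref{eq:proj} gives
$$\int_{S^2}\gamma_i\cup w=\int_{X^r}\mathsf b\big((f_i\otimes f_i)w\big)=\int_{X^r}\mathsf b\big((f_i\otimes1)w\big)=\int_{\Gamma(f_i)}w.$$
By Poincar\'e duality, $\gamma_i$ and $\cl\Gamma(f_i)$ have the same image in the ordinary cohomology of every open substack of finite type. Hence either may replace the other in the integral of a product in which some other factor has compact support.

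By Lemma~\ref{lem:proper}, the refined intersection $\Gamma(f_1)\cdot\Gamma(f_2)$ has a class $\kappa\in H^{4r}_c(S^2)$ lifting $\cl\Gamma(f_1)\cup\cl\Gamma(f_2)$. Therefore
\begin{align*}
\Gamma(f_1)\cdot\Gamma(f_2)\cdot\Gamma(f_3)&=\int_{S^2}\kappa\cup\cl\Gamma(f_3)=\int_{S^2}\kappa\cup\gamma_3\\
&=\int_{S^2}\cl\Gamma(f_1)\cup\cl\Gamma(f_2)\cup\gamma_3=\int_{S^2}\gamma_1\cup\gamma_2\cup\gamma_3.
\end{align*}

Let $\mathsf t\colon\bA_\Pi\to\CC[-2r]$ be restriction to the diagonal followed by integration along $S\to X^r$. Let $\mathsf b_\Pi$ be the product pairing on $\bA_\Pi$. Its dual tensor is $\gamma_\Pi=\gamma_1\otimes\gamma_2\otimes\gamma_3$. The small diagonal in the third fiber power of $S^2$ is $\Delta^r\times_{X^r}\Delta^r$ in $S^3\times_{X^r}S^3$. So the last integral equals $\int_{X^r}(\mathsf t\otimes\mathsf t)(\gamma_\Pi)$.

By Poincar\'e duality on $X^r$, a morphism $\bA_\Pi\to\CC[-2r]$ is determined by the linear form which it induces on $H_\Pi$. The definition of $\Delta^r_\Pi$ thus says that $\mathsf t=\mathsf b_\Pi(\Delta^r_\Pi\otimes\,\cdot\,)$. We conclude that
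\[\int_{X^r}(\mathsf t\otimes\mathsf t)(\gamma_\Pi)=\int_{X^r}\mathsf b_\Pi(\Delta^r_\Pi\otimes\Delta^r_\Pi)=(\Delta^r_\Pi,\Delta^r_\Pi).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
We follow the positivity argument of \cite[Appendix B]{YZ1}. The representation $\sigma_{\pi_1}$ is not induced from $K_0$, so it is geometrically irreducible, and hence $g_k\ge2$. By Propositions~\ref{prop:analytic} and \ref{prop:choice}, $\widetilde L(s+1/2,\Pi)$ is a Laurent polynomial in $q^s$, invariant under $s\mapsto-s$. The Euler product shows that its leading term is $q^{8(g_k-1)s}$. Since $\sigma_{\pi_1}\otimes\sigma_{\pi_2}\otimes\sigma_{\pi_3}$ is pure of weight $0$, the zeros lie on $\operatorname{Re}(s)=0$ by \cite{Del}. Thus there are real numbers $\vartheta_j$ with
$$\widetilde L(s+1/2,\Pi)=\prod_{j=1}^{8g_k-8}\big(q^s+q^{-s}-2\cos\vartheta_j\big).$$
Each factor is even, has a non-negative constant term, and has positive Taylor coefficients in all positive even degrees. So the Taylor coefficients of the product are positive in every even degree $r\ge r_0$. As $C_\Pi>0$, the result follows from Theorem~\ref{thm:main}.
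\end{proof}

\end{document}
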